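\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\B{\mathbf{B}}
\def\S{\mathbf{S}}
\def\T{\mathbf{T}}
\def\II{{\rm II}}
\def\Ric{{\rm Ric}}
\def\vol{{\rm vol}}
\def\loc{{\rm loc}}
\def\Acal{\mathcal{A}}
\def\Bcal{\mathcal{B}}

\title{Integral rigidity of spheres via $\mu$-bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By slicing a manifold with monotone families of $\mu$-bubbles, we prove a sharp integral version of Llarull's theorem. It holds in every dimension $n\ge3$ and assumes neither a spin structure nor a pointwise curvature bound. For $n\ge5$ it implies that every metric $g\ge\hat g$ on the unit sphere satisfies $\int (K-R_g)_+^3\ge (K-n(n-1))^3\,\vol(\S^n)$ for all $K>n(n-1)$, with equality only if $g=\hat g$. Flat tori and spherical caps are also treated.
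\end{abstract}

\maketitle

\section{Introduction}

One way to learn what scalar curvature controls is to ask whether a model space can be made larger and more curved at the same time (see \cite{Gromov}). For the unit sphere $(\S^n,\hat g)$ the answer is no.

\begin{theorem}\label{Llarull} {\rm (Llarull; Wang--Wang--Xie--Zhu)}
Let $(M^n,g)$ be a closed connected oriented manifold with $R_g\ge n(n-1)$, where $n\ge3$. Then every smooth $1$-Lipschitz map $M\to\S^n$ of nonzero degree is an isometry.
\end{theorem}

Llarull \cite{Llarull} proved this for spin manifolds. Hu, Liu and Shi \cite{HLS}, who established the rigidity of $3$-dimensional spherical caps with $\mu$-bubbles, observed that a purely variational proof was missing. The spin assumption was later removed in dimension four \cite{CWXZ}, and recently in all dimensions \cite{WWXZ}.

Theorem~\ref{Llarull} produces one point at which $R_g\le n(n-1)$. It does not say how many such points there are, and it gives no further information once the curvature bound fails on a small set. This raises the following.

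\begin{question}
If $(M,g)$ dominates the unit sphere, must $R_g$ be at most about $n(n-1)$ on a set with as much volume as the sphere? Can this be avoided by making $R_g$ very negative on a small set?
\end{question}

We answer this with sharp inequalities. Write $x_+=\max\{x,0\}$, and let $|df|_1$ be the trace norm of $df$, that is, the sum of its singular values. Every $1$-Lipschitz map between $n$-manifolds satisfies $|df|_1\le n$. Our first result is the easiest to state.

\begin{theorem}\label{powerThm}
Let $(M^n,g)$ be a closed connected oriented manifold, and let $f:M\to\S^n$ be a smooth map of nonzero degree with $|df|_1\le n$. Put $m=3$ if $n\ge5$, and $m=10$ if $n=4$. Then, for every $K>n(n-1)$,
\[
	\int_M (K-R_g)_+^m\ \ge\ |\deg f|\,\big(K-n(n-1)\big)^m\,\vol(\S^n).
\]
Equality holds for some $K$ only if $f$ is an isometry.
\end{theorem}

This is a consequence of our main result, which includes dimension three and measures the negative part of the curvature in a weaker norm. For $n\ge3$ set
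\begin{equation}\label{PsiDef}
	p=\frac{2(n+1)}{n+2},\qquad \Psi(t)=(n+1)\int_0^1\Big(1+\frac{t}{r^2}\Big)_+^p\,r^n\,dr .
\end{equation}
The function $\Psi$ is convex and nondecreasing. It vanishes for $t\le-1$, equals $1$ at $t=0$, and grows like $t^p$.

\begin{theorem}\label{mainThm}
Let $(M^n,g)$ be a closed connected oriented manifold with $n\ge3$, and let $f:M\to\S^n$ be a smooth map of nonzero degree with $|df|_1\le n$. Then, for every $K>0$,
\begin{equation}\label{mainIneq}
	\int_M\Psi\Big(\frac{n(n-1)-R_g}{K}\Big)\ \ge\ |\deg f|\,\vol(\S^n).
\end{equation}
Equality holds for some $K$ only if $f$ is an isometry.
\end{theorem}

\begin{cor}\label{volCor}
In the setting of Theorem~\ref{mainThm}, for every $K>0$,
\[
	\vol\{R_g<n(n-1)+K\}^{\frac1p}\ \ge\ \big(|\deg f|\,\vol(\S^n)\big)^{\frac1p}
	-\Big(\frac{n+2}{n-2}\Big)^{\frac1p}\,\frac{\|(n(n-1)-R_g)_+\|_{L^p}}{K}.
\]
\end{cor}

No bound on the volume, the diameter or the isoperimetric constant is assumed. Note also that $p<2$ in every dimension, so for $n\ge4$ the exponent lies below the scale-invariant exponent $n/2$. Letting $K\to0$ shows that $R_g>n(n-1)$ cannot hold everywhere, which is the main content of Theorem~\ref{Llarull}; our proof does not use that theorem.

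The same method gives a sharp quantitative form of the theorem of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL} on tori.

\begin{theorem}\label{torusThm}
Let $(M^n,g)$ be a closed connected oriented manifold with $n\ge2$, let $\T^n$ be a flat torus, and let $f:M\to\T^n$ be a smooth map of nonzero degree with $|df|_1\le n$. Then, for every $K>0$,
\[
	\int_M(K-R_g)_+^{\frac{2n}{n+1}}\ \ge\ |\deg f|\,K^{\frac{2n}{n+1}}\,\vol(\T^n).
\]
Equality holds for some $K$ only if $f$ is a Riemannian covering.
\end{theorem}

An integral version of the cap theorem of \cite{HLS} is given in Corollary~\ref{capCor}.

Quantitative forms of Theorem~\ref{Llarull} have been studied in connection with its stability, in dimension three \cite{ABK} and for spin manifolds \cite{HZ}. For negative curvature, Gromov's bound on the simplicial volume by $\int (-R_g)_+^{n/2}$ was recently proved, with a dimensional constant, in \cite{OAI}. To our knowledge, Theorems~\ref{powerThm} and \ref{mainThm} are new even when $M=\S^n$ and $f$ is the identity. We do not settle the area-nonincreasing version of Theorem~\ref{Llarull} for non-spin manifolds, which is listed as open in \cite{WWXZ}; see Remark~\ref{openRmk}.

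Let us describe the proof. Given a map $F:X^k\to\R^k$ and a positive function $\kappa$, consider the $\mu$-bubbles with $\mu=\kappa(t-F_1)$. They are nested in $t$, and their normal speed $u$ plays two roles. It contributes the term $2\kappa/u$ to the weighted scalar curvature of a slice, and it is the Jacobian in the coarea formula. Repeating this $k$ times bounds the degree of $F$ by an integral over $X$ (Theorem~\ref{sliceThm}), much as in the Alexandrov--Bakelman--Pucci method. This double use of the speed is due to \cite{OAI}, where it gives a degree estimate for maps to a cube. So is the idea of moving the remaining map away from the singular set of a slice. The blow-up at the singular set follows \cite{BHHSZ,BW,BZ}.

Two further steps lead to sharp inequalities. First, we keep the trace norm of the derivative and let $\kappa$ vary from point to point. The variation costs $|\nabla\log\kappa|^2$, and this cost is cancelled exactly when $\kappa$ is also used as the weight. Choosing $\kappa$ to solve a semilinear equation then produces the exponent $p$. Second, following \cite{WWZ,WWXZ}, we pass to the cone over $M$. In place of the capillary boundary used there we introduce a steep convex radial weight, whose effect on the curvature is cancelled by a radial term in $\mu$. Thus only interior regularity theory is needed.

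\section{Elements of the $\mu$-bubble technique}\label{Sec_muB}

In this section we recall the basic properties of weighted $\mu$-bubbles (cf. \cite[Section 5]{Gromov}) and prove three lemmas about them. Throughout, $(X^k,g)$ is a Riemannian manifold without boundary, not necessarily complete or connected, and $\rho$ is a smooth positive function. Integrals are taken with respect to the unweighted Riemannian measures.

\subsection{Weighted $\mu$-bubbles}\

Let $\Delta_\rho=\Delta+\langle\nabla\log\rho,\nabla\,\cdot\,\rangle$, and let
\[
	S_\rho=R_g-2\Delta\log\rho-|\nabla\log\rho|^2
\]
be Perelman's weighted scalar curvature \cite{Perelman}. For a smooth $w>0$ we have
\begin{equation}\label{changeWeight}
	S_{\rho w}=S_\rho-\frac{2\Delta_\rho w}{w}+|\nabla\log w|^2 .
\end{equation}
Given $\mu\in C^\infty(X)$, a Caccioppoli set $\Omega$ is a \emph{$\mu$-bubble} if it minimizes
\[
	\Acal^\mu(\Omega)=\int_{\partial^*\Omega}\rho-\int_\Omega\mu\rho
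\]
under compactly supported changes. For $k\ge2$ the first term is the perimeter in the metric $\rho^{2/(k-1)}g$. The following facts are therefore standard (see \cite[Part III]{Maggi} and \cite{Morgan}); for $k=1$ they are elementary.
\begin{enumerate}[\quad\rm(1)]
\item The boundary of a $\mu$-bubble is a disjoint union $\Sigma\sqcup Z$. Here $\Sigma$ is a smooth hypersurface with $H+\nu(\log\rho)=\mu$, where $\nu$ is the outward normal. The set $Z$ is closed, is empty if $k\le7$, and has Hausdorff dimension at most $k-8$.
\item If $\mu_i\to\mu$ smoothly on compact sets, any sequence of $\mu_i$-bubbles subconverges in $L^1_\loc$ to a $\mu$-bubble. Near any compact subset of the regular part of the limit, the boundaries are normal graphs that converge smoothly.
\end{enumerate}

\begin{lemma}\label{barrierLemma}
There is a constant $\Gamma_k$ with the following property. Let $B_r(x)\Subset X$ be a normal coordinate ball on which $\frac12 g_{\rm eucl}\le g\le2g_{\rm eucl}$ and $\sup\rho\le2\inf\rho$. If $\mu\ge\Gamma_k/r$ on $B_r(x)$, then every $\mu$-bubble contains $B_{r/4}(x)$. If $\mu\le-\Gamma_k/r$ on $B_r(x)$, then every $\mu$-bubble is disjoint from $B_{r/4}(x)$.
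\end{lemma}

\begin{proof}
By passing to complements, it suffices to treat the first case. Put $m(s)=\vol(B_s\setminus\Omega)$. Comparing $\Omega$ with $\Omega\cup B_s$ and using the isoperimetric inequality, we get
\[
	m^{\frac{k-1}{k}}+\frac{\Gamma_k}{r}\,m\le C(k)\,m'
\]
for almost every $s<r$ with $m(s)>0$. If $m(r/4)>0$, the first term gives $m(r/2)\ge c(k)r^k$, while the second gives $m(r/2)\le e^{-\Gamma_k/2C(k)}m(r)$. These are incompatible when $\Gamma_k$ is large.
\end{proof}

\subsection{Monotone families and their speed}\

\begin{lemma}\label{speedLemma}
Suppose that $\vol(X)<\infty$. Let $\kappa>0$ and $\varphi$ be smooth functions, and put $\mu_t=\kappa(t-\varphi)$. There is a family of $\mu_t$-bubbles $\Omega_t$, increasing in $t\in\R$, with the following property. If $G\ge0$ is bounded and continuous, then for almost every $t$ the regular part $\Sigma$ of $\partial\Omega_t$ carries a smooth integrable function $u>0$ such that
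\begin{equation}\label{coarea}
	\int_\Sigma Gu\le\frac{d}{dt}\int_{\Omega_t}G
\end{equation}
and
\begin{equation}\label{sliceCurv}
	S^\Sigma_{\rho u}=S_\rho+\mu_t^2+2\nu(\mu_t)+\frac{2\kappa}{u}+|\II|^2+|\nabla\log u|^2 .
\end{equation}
When $k=1$, the left side of \eqref{sliceCurv} and the last two terms are zero.
\end{lemma}

\begin{proof}
On a compact smooth domain, $\Acal^{\mu_t}$ (with the relative perimeter) has a minimizer. If $\Omega$ and $\Omega'$ are minimizers for $t<t'$, then
\[
	\Acal^{\mu_t}(\Omega\cap\Omega')+\Acal^{\mu_{t'}}(\Omega\cup\Omega')
	\le\Acal^{\mu_t}(\Omega)+\Acal^{\mu_{t'}}(\Omega')-(t'-t)\int_{\Omega\setminus\Omega'}\kappa\rho ,
\]
so $\Omega\subset\Omega'$. Exhausting $X$ by such domains and using (2), we obtain nested $\mu_t$-bubbles for all rational $t$. Decreasing limits of these give $\Omega_t$ for the remaining $t$.

Fix a value $t$ at which the monotone functions $\vol(\Omega_t)$ and $\int_{\Omega_t}G$ are differentiable. By (2), over any compact part of $\Sigma$ and for small $\tau>0$, the boundary of $\Omega_{t+\tau}$ is the normal graph of a function $v_\tau\ge0$, and $v_\tau\to0$ smoothly. Subtracting the two mean curvature equations, we see that $v_\tau/\tau$ solves a linear elliptic equation whose coefficients converge smoothly to those of
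\begin{equation}\label{Jacobi}
	-\Delta^\Sigma_\rho u-\big(|\II|^2+(\Ric-\nabla^2\log\rho)(\nu,\nu)+\nu(\mu_t)\big)u=\kappa .
\end{equation}
Since $\vol(\Omega_{t+\tau}\setminus\Omega_t)=O(\tau)$, the functions $v_\tau/\tau$ are locally bounded in $L^1$. By interior estimates they subconverge smoothly to a solution $u\ge0$ of \eqref{Jacobi} on $\Sigma$. As $\kappa>0$, the function $u$ has no zeros. Fatou's lemma gives \eqref{coarea}, and the same argument with $G=1$ shows that $u$ is integrable.

Finally, the Gauss equation and the identity $H+\nu(\log\rho)=\mu_t$ give
\[
	S^\Sigma_\rho=S_\rho+\mu_t^2-|\II|^2-2(\Ric-\nabla^2\log\rho)(\nu,\nu).
\]
Together with \eqref{changeWeight} and \eqref{Jacobi}, this yields \eqref{sliceCurv}.
\end{proof}

\subsection{A potential for the singular set}\

\begin{lemma}\label{potentialLemma}
Let $\Sigma\sqcup Z$ be the boundary of a $\mu$-bubble, let $U\supset Z$ be open, and let $\eta>0$. There is a smooth function $w\ge1$ on $\Sigma$ such that
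\begin{enumerate}[\quad\rm(a)]
\item $\Delta^\Sigma_\rho w\le\eta$ on $\Sigma$, and $w<2$ outside $U$;
\item $w\to\infty$ at every point of $Z$;
\item $\int_\gamma w^{1/4}=\infty$ for every path $\gamma$ in $\Sigma$ that converges to a point of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ is empty, take $w=1$. Otherwise $k\ge8$; put $\sigma=k-\frac72$. Write $Z$ as an increasing union of compact sets $Z_i$. For $x\in Z_i$, let $d_x$ be the distance from $x$ in $X$. The mean curvature of $\Sigma$ is bounded near $Z_i$, so for small $d_x$ we have $\Delta^\Sigma_\rho d_x^2\ge2(k-1)-Cd_x$, and hence
\[
	\Delta^\Sigma_\rho d_x^{-\sigma}\le-\sigma d_x^{-\sigma-2}(k-3-\sigma-Cd_x)\le0 .
\]
Cutting off $d_x^{-\sigma}$ at a small radius that depends only on $i$, we get functions $\Gamma_x\ge0$ with $\Delta^\Sigma_\rho\Gamma_x\le C_i$.

Since $\sigma-4>k-8$, we can cover $Z_i$ by finitely many balls $B_{r_j}(x_j)$, with $x_j\in Z_i$ and $r_j<1/i$, for which $\sum r_j^{\sigma-4}$ is as small as we wish. The function $w_i=\sum_jr_j^{\sigma-4}\Gamma_{x_j}$ then satisfies $w_i\ge2^{-\sigma}r_j^{-4}$ on $B_{2r_j}(x_j)$. Choose the covers so that $w=1+\sum_iw_i$ converges smoothly on $X\setminus Z$ and satisfies (a). The lower bound on $w_i$ gives (b). A path as in (c) crosses one of the annuli $B_{2r_j}\setminus B_{r_j}$ for every large $i$, and each crossing contributes at least $2^{-\sigma/4}$ to the integral. These crossings occur arbitrarily late along the path, which proves (c).
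\end{proof}

\section{A slicing inequality}\label{Sec_slice}

This section is devoted to an inequality that bounds the degree of a map by a curvature integral. It is formulated for noncompact manifolds, since the regular part of a slice need not be compact.

\begin{definition}\label{configDef}
A \emph{$k$-configuration} $(X,g,\rho,\kappa,F)$ consists of an oriented Riemannian $k$-manifold $(X,g)$ without boundary, smooth positive functions $\rho$ and $\kappa$, and a smooth map $F:X\to\R^k$. We require that $\kappa^2g$ be complete and that, outside a compact set,
\begin{equation}\label{ends}
	|F|\ge4^k,\qquad |dF|_1\le\tfrac18\kappa|F|^2,\qquad 4|\nabla\log\kappa|^2-S_\rho\le\tfrac18\kappa^2|F|^2 .
\end{equation}
\end{definition}

The map $F$ is proper over the open ball of radius $4^k$, and $\deg F$ denotes its degree over that ball. For $y\in\R^k$ and $0<a\le1$, put
\begin{equation}\label{BDef}
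	h_y=\kappa(y-F),\qquad \Bcal_y=2|dh_y|_1-|h_y|^2-S_\rho,\qquad
	G_a=\max_{|y|\le a}\Big(\frac{\Bcal_y}{2k\kappa}\Big)_+^k .
\end{equation}
Let $\B^k_a\subset\R^k$ be the ball of radius $a$.

\begin{theorem}\label{sliceThm}
Every $k$-configuration satisfies
\[
	|\deg F|\,\vol(\B^k_a)\le\int_XG_a .
\]
\end{theorem}

The proof is by induction on $k$. We first modify $\kappa$ near infinity in order to confine the $\mu$-bubbles (Lemma~\ref{confineLemma}). We then turn almost every slice into a $(k-1)$-configuration (Proposition~\ref{stepProp}).

\subsection{Confining the $\mu$-bubbles}\

\begin{lemma}\label{negLemma}
Let $\Lambda\ge1$ be smooth with $|\nabla\log\Lambda|\le\frac1{12}\Lambda\kappa$, and form $\Bcal_y$ with $\Lambda\kappa$ in place of $\kappa$. If $|y|\le1$, then $\Bcal_y\le0$ wherever the original data satisfy \eqref{ends}. In particular, $G_a$ has compact support.
\end{lemma}

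\begin{proof}
Write $\kappa_1=\Lambda\kappa$ and $s=|y-F|$, so that $s\ge\frac34|F|\ge3$. Then
\begin{align*}
	\Bcal_y&\le2\kappa_1|dF|_1+2\kappa_1s\big(|\nabla\log\kappa|+\tfrac1{12}\kappa_1\big)-\kappa_1^2s^2-S_\rho\\
	&\le2\kappa_1|dF|_1+4|\nabla\log\kappa|^2-S_\rho-\tfrac23\kappa_1^2s^2
	\le\big(\tfrac14+\tfrac18-\tfrac38\big)\kappa_1^2|F|^2=0 .\qedhere
\end{align*}
\end{proof}

Write $F=(F_1,F')$, and set
\[
	L=4^{k-1},\qquad \mu_t=\kappa(t-F_1),\qquad E=9|\nabla\log\kappa|^2+2\kappa|dF|_1-S_\rho+1 .
\]

\begin{lemma}\label{confineLemma}
Without changing $\deg F$ or $\int G_a$, we can shrink $X$ and modify $\kappa$ so that $\vol(X)<\infty$, the metric $\kappa^2g$ is complete, and the following hold outside a compact set $D$ that contains the support of $G_a$:
\begin{enumerate}[\quad\rm(a)]
\item $|F|\ge4L$, $|dF|_1\le\kappa$ and $E\le\kappa^2$;
\item if $|t|\le1$ and $|F'(x)|\le3L$, then every $\mu_t$-bubble contains a neighborhood of $x$ when $F_1(x)<0$, and misses a neighborhood of $x$ when $F_1(x)>0$.
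\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_0$ be the compact set in Definition~\ref{configDef}, and discard the components of $X$ that do not meet it. By completeness there is a smooth proper function $\tau\ge0$ with $|\nabla\tau|\le\kappa$. Put $\epsilon=1/(12\max\{1,\Gamma_k\})$. For large $T$, choose a smooth nondecreasing $\Lambda:[0,T)\to[1,\infty)$ such that $\Lambda=1$ near $\tau(D_0)$, $\Lambda'\le\epsilon\Lambda^2$, and $\Lambda(\tau)=1/(\epsilon(T-\tau))$ near $T$.

Replace $X$ by $\{\tau<T\}$ and $\kappa$ by $\kappa_1=\Lambda(\tau)\kappa$. Lemma~\ref{negLemma} shows that $G_a$ is unchanged. The metric $\kappa_1^2g$ is complete because $\int_0^T\Lambda=\infty$. The data $g,\rho,\kappa,F$ are smooth on the compact set $\{\tau\le T\}$. As $\tau\to T$, we have $\kappa_1\to\infty$ and eventually $|\nabla\log\kappa_1|\le2\epsilon\kappa_1$. This gives (a).

For (b), let $\tau(x)$ be close to $T$ and put $r=(T-\tau(x))/(4\kappa(x))$. Then $r$ is small, $B_r(x)\Subset\{\tau<T\}$, and $\kappa_1\ge1/(12\epsilon r)\ge\Gamma_k/r$ on $B_r(x)$. Since $|F_1(x)|\ge\sqrt7L$, we also have $|t-F_1|\ge1$ on this ball. Now apply Lemma~\ref{barrierLemma}.
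\end{proof}

From now on we work with the modified data. Apply Lemma~\ref{speedLemma} with $\varphi=F_1$ and $G=G_a$. Fix $t\in(-a,a)$ for which its conclusions hold, and write $\partial\Omega_t=\Sigma\sqcup Z$.

Let $\omega$ be a $(k-1)$-form of integral one, compactly supported in $\B_2^{k-1}$; for $k=1$ take $\omega=1$. Let $\vartheta$ be a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. By Lemma~\ref{confineLemma}(b), the form $(\chi_{\Omega_t}-\vartheta(F_1))F'^*\omega$ has compact support. Stokes' theorem therefore gives
\begin{equation}\label{degSlice}
	\Big|\int_\Sigma F'^*\omega\Big|=\Big|\int_Xd(\vartheta\circ F_1)\wedge F'^*\omega\Big|=|\deg F| .
\end{equation}

\subsection{The inductive step}\

\begin{prop}\label{stepProp}
Suppose that $k\ge2$ and that Theorem~\ref{sliceThm} holds in dimension $k-1$. Then, with $a'=\sqrt{a^2-t^2}$,
\[
	|\deg F|\,\vol(\B^{k-1}_{a'})\le\int_\Sigma G_au .
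\]
\end{prop}

\begin{proof}
\emph{Step 1: new data on $\Sigma$.} The set $F'(Z\cap D)$ is compact and has measure zero, and $|F'|>3L$ on $\partial\Omega_t\setminus D$. We can thus fix $y_0\in\B_1^{k-1}$ and $0<\delta<1$ such that $|F'-y_0|\ge2\delta$ on $Z$. Let $0<\eta<1$, let $U\subset\{|F'-y_0|>\delta\}$ be an open neighborhood of $Z$, and let $w$ be given by Lemma~\ref{potentialLemma}. Below, $C$ denotes constants that do not depend on $\eta$, $U$ or $w$.

Fix smooth functions $b$ on $\R^{k-1}$ and $\chi,\lambda$ on $[1,\infty)$ as follows:
\begin{itemize}
\item $b\ge0$ is supported in $\B_{3L}^{k-1}$ and equals $2L/\delta$ on $\B_{2L}^{k-1}$;
\item $0\le\chi\le1$, with $\chi=0$ on $[1,2]$ and $\chi=1$ on $[4,\infty)$;
\item $\lambda=1$ on $[1,4]$, $0\le s\lambda'(s)/\lambda(s)\le\frac14$, and $\lambda(s)$ is a multiple of $s^{1/4}$ for large $s$.
\end{itemize}
On $\Sigma$ define
\[
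	\tilde\rho=\rho uw^{1/2},\qquad\tilde\kappa=\lambda(w)\kappa,\qquad
	\tilde F=y_0+\big(1+\chi(w)b(F')\big)(F'-y_0).
\]
Then $\tilde F=F'$ where $w\le2$ and also outside $D$. Where $w\ge4$ we have $|\tilde F|\ge2L-2\ge L$. By \eqref{changeWeight},
\[
	S^\Sigma_{\tilde\rho}=S^\Sigma_{\rho u}-\frac{\Delta^\Sigma_\rho w}{w}+\tfrac34|\nabla\log w|^2-\langle\nabla\log u,\nabla\log w\rangle .
\]
We absorb the last term using the term $|\nabla\log u|^2$ in \eqref{sliceCurv}, and obtain
\begin{equation}\label{newCurv}
	S^\Sigma_{\tilde\rho}\ge S_\rho+\mu_t^2+2\nu(\mu_t)+\frac{2\kappa}{u}+\tfrac12|\nabla\log w|^2-\eta .
\end{equation}

\emph{Step 2: the new data form a $(k-1)$-configuration.} A divergent path in $\Sigma$ of finite $\tilde\kappa^2g$-length would converge in $X$ to a point of $Z$, contrary to Lemma~\ref{potentialLemma}(c). So $\tilde\kappa^2g$ is complete on $\Sigma$. Next,
\[
	4|\nabla\log\tilde\kappa|^2\le8|\nabla\log\kappa|^2+\tfrac12|\nabla\log w|^2,\qquad
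	-\mu_t^2-2\nu(\mu_t)\le|\nabla\log\kappa|^2+2\kappa|dF|_1 .
\]
With \eqref{newCurv}, these give $4|\nabla\log\tilde\kappa|^2-S^\Sigma_{\tilde\rho}\le E$.

Hence \eqref{ends} holds for the new data on $\Sigma\setminus D$, by Lemma~\ref{confineLemma}(a) and the bound $|\tilde F|\ge4$. On $\Sigma\cap D\cap\{w\ge4\}$, both $E$ and $|d\tilde F|_1$ are at most $C$, while $\tilde\kappa\ge\lambda(w)/C$. So \eqref{ends} also holds on $\Sigma\cap D\cap\{w\ge W\}$, for some $W\ge4$ independent of $\eta$, $U$ and $w$. The remaining set $\Sigma\cap D\cap\{w\le W\}$ is compact by Lemma~\ref{potentialLemma}(b).

If $\omega$ is supported in the $\delta$-ball about $y_0$, then $\tilde F^*\omega=F'^*\omega$. Thus $|\deg\tilde F|=|\deg F|$ by \eqref{degSlice}.

\emph{Step 3: the new integrand.} Let $\tilde\Bcal_{y'}$ and $\tilde G=\tilde G_{a'}$ be the quantities \eqref{BDef} for the new configuration. By Lemma~\ref{negLemma}, $\tilde G$ vanishes outside $\Sigma\cap D\cap\{w\le W\}$.

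Consider first a point of $\Sigma\cap D$ with $w<2$. Let $|y'|\le a'$ and $y=(t,y')$, so that $h_y=(\mu_t,h')$ with $h'=\tilde\kappa(y'-\tilde F)$ near this point. Deleting the off-diagonal blocks of a matrix does not increase its trace norm. Hence $|\nu(\mu_t)|+|d^\Sigma h'|_1\le|dh_y|_1$, and \eqref{newCurv} gives
\[
	\tilde\Bcal_{y'}+\frac{2\kappa}{u}\le\Bcal_y+\eta .
\]
If $\tilde\Bcal_{y'}>0$, the inequality of arithmetic and geometric means yields
\[
	\Big(\frac{\tilde\Bcal_{y'}}{2(k-1)\kappa}\Big)^{k-1}\frac1u\le\Big(\frac{\Bcal_y+\eta}{2k\kappa}\Big)^k .
\]
Therefore $\tilde G\le(G_a+C\eta)u$ at such a point.

At a point of $\Sigma\cap D$ with $2\le w\le W$, the derivative of $\tilde\kappa(y'-\tilde F)$ is at most $C(1+|\nabla\log w|)$. By \eqref{newCurv}, it follows that $\tilde\Bcal_{y'}\le C-2\kappa/u$. So $\tilde G\le C$, and $\tilde G=0$ unless $u\ge1/C$. In either case $\tilde G\le Cu$. All these points lie in $U$.

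The inductive hypothesis now gives
\[
	|\deg F|\,\vol(\B^{k-1}_{a'})\le\int_\Sigma G_au+C\eta\int_\Sigma u+C\int_{\Sigma\cap U}u .
\]
Since $u$ is integrable, the proposition follows by letting $\eta\to0$ and shrinking $U$ to $Z$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{sliceThm}.}
If $k=1$, then $\Sigma$ has at least $|\deg F|$ points, by \eqref{degSlice}. At each of them \eqref{sliceCurv} gives $2\kappa/u\le\Bcal_t$, so $G_au\ge1$. Thus the conclusion of Proposition~\ref{stepProp} holds for $k=1$, with $\vol(\B^0_{a'})=1$. For $k\ge2$ it holds by induction. In both cases \eqref{coarea} gives
\[
	|\deg F|\,\vol(\B^{k-1}_{a'})\le\frac d{dt}\int_{\Omega_t}G_a
\]
for almost every $t\in(-a,a)$. Integrating in $t$ completes the proof.
\qed

\section{Comparison with the sphere}\label{Sec_sphere}

We now apply Theorem~\ref{sliceThm} to the cone over $M$. The first task is to choose $\rho$ and $\kappa$.

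\subsection{A choice of weight}\

For $k\ge2$ and $w>0$, put
\[
	p=\frac{2k}{k+1},\qquad q=\frac{k+1}{k-1},\qquad \Xi(w)=\Big(1+\frac pk\cdot\frac{w^q-1}{w}\Big)_+^k ,
\]
and set $\Xi(0)=0$. The exponents $p$ and $1+q$ are conjugate.

\begin{lemma}\label{weightLemma}
We have $\Xi(w)\le w^{1+q}$, with equality only for $w\in\{0,1\}$. If $K>0$, $\rho=w$ and $\kappa=Kw/(2p)$ for a smooth function $w>0$ on $(X^k,g)$, then for every $y\in\R^k$
\begin{equation}\label{crude}
	\Bcal_y\le2\kappa|dF|_1+\frac{2\Delta w}{w}-R_g .
\end{equation}
Consequently, $(\Bcal_y/2k\kappa)_+^k\le\Xi(w)$ wherever $|dF|_1\le k$ and
\begin{equation}\label{superSol}
	-2\Delta w+(R_g-K)w+Kw^{1+q}\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $1/q=1-p/k$, strict concavity gives $w\le1+(1-\frac pk)(w^q-1)$, with equality only at $w=1$. This is equivalent to $1+\frac pk(w^q-1)/w\le w^{q-1}$, and $(q-1)k=1+q$. This proves the first assertion.

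For \eqref{crude}, note that $|dh_y|_1\le\kappa|dF|_1+|h_y||\nabla\log w|$ and $2|h_y||\nabla\log w|-|h_y|^2\le|\nabla\log w|^2$. The last term cancels against the gradient term in \eqref{changeWeight}. Finally, \eqref{superSol} says that $2\Delta w/w-R_g\le K(w^q-1)$.
\end{proof}

Let $(M^n,g)$, $f$ and $K$ be as in Theorem~\ref{mainThm}. Take $k=n+1$, so that $p$ agrees with \eqref{PsiDef}. Consider the cone
\[
	X=(0,\infty)\times M,\qquad g_X=dr^2+r^2g,\qquad R_X=\frac{R_g-n(n-1)}{r^2}.
\]
The map $rf:X\to\R^k$ satisfies $|d(rf)|_1\le k$. Since $\vol(\S^n)=k\,\vol(\B^k_1)$, inequality \eqref{mainIneq} is equivalent to
\begin{equation}\label{coneIneq}
	I:=\int_{\{r\le1\}}\Big(1-\frac{R_X}{K}\Big)_+^p\ \ge\ |\deg f|\,\vol(\B^k_1).
\end{equation}
Put $\alpha=2/q=2n/(n+2)$. As $n\ge3$, we have $1<\alpha<n-1$ and $2p<k$; in particular, $I$ is finite.

\begin{lemma}\label{pdeLemma}
For $0<\epsilon<\frac14$ there is a smooth function $w_\epsilon>0$ on $(0,1]\times M$ such that, with $C$ independent of $\epsilon$:
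\begin{enumerate}[\quad\rm(a)]
\item $w_\epsilon\le Cr^{-\alpha}$, and $\partial_rw_\epsilon=0$ at $r=1$;
\item equality holds in \eqref{superSol} on $\{\epsilon\le r\le1\}$;
\item on $\{r\le\epsilon\}$ we have $w_\epsilon\ge r^{-\alpha}/C$ and $|\Delta w_\epsilon|\le Cr^{-2}w_\epsilon$, and $w_\epsilon=r^{-\alpha}$ for $r\le\epsilon/2$;
\item $\displaystyle\int_{\{\epsilon\le r\le1\}}w_\epsilon^{1+q}\le I+C\epsilon^{n-1-\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[\epsilon,1]\times M$ we solve the equation with $w=\epsilon^{-\alpha}$ at $r=\epsilon$ and $\partial_rw=0$ at $r=1$. Zero is a subsolution. Because $\alpha q=2$, the function $A(r^{-\alpha}+\alpha r)$ is a supersolution for a large constant $A$ independent of $\epsilon$. So there is a solution between the two, and it is positive by the strong maximum principle.

The rescaled functions $\epsilon^\alpha w(\epsilon r,x)$ are uniformly bounded on $[1,3]\times M$ and equal $1$ at $r=1$. They solve the same equation with $R_X-\epsilon^2K$ in place of $R_X-K$. By Schauder estimates, all their derivatives are uniformly bounded near $r=1$. Hence $w$ has an extension satisfying (c), and $|\partial_rw|\le C\epsilon^{-\alpha-1}$ at $r=\epsilon$.

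Integrating the equation and using Young's inequality, we get
\[
	\int w^{1+q}\le\int\Big(1-\frac{R_X}{K}\Big)_+w+C\epsilon^{n-1-\alpha}
	\le\frac Ip+\frac1{1+q}\int w^{1+q}+C\epsilon^{n-1-\alpha},
\]
where the integrals are over $\{\epsilon\le r\le1\}$. This gives (d).
\end{proof}

\subsection{A configuration on the cone}\

\begin{prop}\label{coneProp}
As $\epsilon\to0$,
\[
	|\deg f|\,\vol(\B^k_1)\le\int_{\{\epsilon\le r\le1\}}\Xi(w_\epsilon)+o(1).
\]
\end{prop}

\begin{proof}
Let $0<\delta<\frac14$. We first extend $w_\epsilon$ to $X$. Choose a smooth function $\tau(r)$ that equals $r$ for $r\le1-\delta$, is constant for $r\ge1$, and satisfies $0\le\tau'\le1$ and $|\tau''|\le C/\delta$. Put $w(r,x)=w_\epsilon(\tau(r),x)$. By the Neumann condition, $w$, $1/w$ and $\Delta w$ are bounded on $\{r\ge1-\delta\}$, uniformly in $\delta$.

Next let $\phi(r)$ be a smooth convex function that vanishes for $r\le1$ and has constant slope for $r\ge1+\delta$; this slope will be chosen below. Let $\chi(r)$ be a logarithmic cutoff with values in $[0,1]$, equal to $1$ near $0$ and to $0$ for $r\ge\epsilon$, with $\int|\chi'|^kr^{k-1}dr\le\epsilon$. Fix a unit vector $e\in\R^k$, and define
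\[
	\rho=e^{-\phi}w,\qquad\kappa=\frac{K}{2p}\,w,\qquad F=\Big(r+\frac{\phi'}{\kappa}\Big)f+4^{k+1}\chi\,e .
\]

These data form a $k$-configuration. As $r\to\infty$, we have $|F|\to\infty$, while $1/\kappa$, $|dF|_1$, $|\nabla\log\kappa|$ and $S_\rho$ stay bounded. Near $r=0$, we have $|F|\ge4^k$, $|dF|_1\le k$ and $|S_\rho|+|\nabla\log\kappa|^2\le Cr^{-2}$, while $\kappa$ is a multiple of $r^{-\alpha}$ with $\alpha>1$. So \eqref{ends} holds at both ends, and $\kappa^2g_X$ is complete. Counting the preimages of points near $-e/2$ shows that $|\deg F|=|\deg f|$. It remains to estimate $G_1$ in three regions.

\emph{The region $r\le\epsilon$.} By \eqref{crude} and Lemma~\ref{pdeLemma}(c), we have $G_1\le C(1+|\chi'|+r^{\alpha-2})^k$. As $\alpha>1$, the integral of $G_1$ over this region tends to zero with $\epsilon$, uniformly in $\delta$.

\emph{The region $\epsilon\le r\le1-\delta$.} Here $F=rf$, and Lemma~\ref{weightLemma} gives $G_1\le\Xi(w_\epsilon)$.

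\emph{The region $r\ge1-\delta$.} Let $|y|\le1$ and $s=y-rf$, so that $h_y=\kappa s-\phi'f$ and $\langle s,f\rangle\le1-r$. Since $|df|_1\le n$ and $\phi',\phi''\ge0$, we have $|d(\phi'f)|_1\le\phi''+n\phi'/r=\Delta\phi$. Also, $\partial_rw=0$ wherever $\phi'\ne0$. Therefore
\begin{align*}
	|dh_y|_1&\le\kappa|s||\nabla\log w|+k\kappa+\Delta\phi,\\
	|h_y|^2&\ge\kappa^2|s|^2+2\kappa\phi'(r-1)+\phi'^2,\\
	S_\rho&=R_X+2\Delta\phi-\phi'^2-\frac{2\Delta w}{w}+|\nabla\log w|^2 .
\end{align*}
The terms $\Delta\phi$ and $\phi'^2$ cancel in $\Bcal_y$, and we are left with
\[
	\Bcal_y\le2k\kappa+\frac{2\Delta w}{w}-R_X-2\kappa\phi'(r-1)\le2\kappa\big(C_\epsilon-\phi'(r-1)\big),
\]
where $C_\epsilon$ does not depend on $\delta$ or $\phi$. Take the final slope of $\phi$ to be $C_\epsilon/\delta$. Then $G_1=0$ for $r\ge1+\delta$, and $G_1\le C_\epsilon^k$ for $|r-1|\le\delta$.

The proposition follows by applying Theorem~\ref{sliceThm} and letting $\delta\to0$.
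\end{proof}

\noindent\emph{Proof of Theorem~\ref{mainThm}.}
Proposition~\ref{coneProp}, Lemma~\ref{weightLemma} and Lemma~\ref{pdeLemma}(d) give
\begin{equation}\label{chain}
	|\deg f|\,\vol(\B^k_1)-o(1)\le\int_{\{\epsilon\le r\le1\}}\Xi(w_\epsilon)\le\int_{\{\epsilon\le r\le1\}}w_\epsilon^{1+q}\le I+o(1).
\end{equation}
This proves \eqref{coneIneq}.

Suppose that equality holds. By Lemma~\ref{pdeLemma}(a) and interior estimates, a subsequence of $w_\epsilon$ converges in $C^2_\loc$ to a solution $w\ge0$ of the same equation on $(0,1)\times M$. The function $r^{-\alpha(1+q)}=r^{-\alpha-2}$ is integrable on $\{r\le1\}$. By dominated convergence, \eqref{chain} then gives $\int\Xi(w)=\int w^{1+q}>0$. So $w\equiv1$ by Lemma~\ref{weightLemma}, and the equation gives $R_X\equiv0$.

Equality in \eqref{mainIneq} now reads $\vol(M)=|\deg f|\,\vol(\S^n)$. Since $|\det df|\le(|df|_1/n)^n\le1$, all singular values of $df$ must equal $1$. Thus $f$ is a Riemannian covering of $\S^n$, and hence an isometry.
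\qed

\subsection{Consequences}\

\noindent\emph{Proof of Corollary~\ref{volCor}.}
Put $t=(n(n-1)-R_g)/K$. For $0<r\le1$ we have $(1+t/r^2)_+\le\chi_{\{t>-1\}}+t_+/r^2$. Apply Minkowski's inequality on $M\times(0,1)$, with the probability measure $(n+1)r^ndr$ on the second factor, and note that $(n+1)\int_0^1r^{n-2p}dr=\frac{n+2}{n-2}$.
\qed

\medskip

\noindent\emph{Proof of Theorem~\ref{powerThm}.}
Write \eqref{coneIneq} as $\int_{\{r\le1\}}(K-R_X)_+^p\ge|\deg f|\,K^p\,\vol(\B^k_1)$. Multiply by $(K_0-K)^{1-p}$ and integrate over $0<K<K_0$. There is a constant $c$ such that
\[
	\int_R^{K_0}(K_0-K)^{1-p}(K-R)^p\,dK=c\,(K_0-R)^2\qquad\text{for all }R<K_0 .
\]
Hence \eqref{coneIneq} also holds with the exponent $2$. After a change of variables, this says that for every $K>0$
\begin{equation}\label{square}
	\int_M\Phi_n\Big(\frac{n(n-1)-R_g}{K}\Big)\ge|\deg f|\,\vol(\S^n),\qquad
	\Phi_n(t)=\int_0^1\big(1+tz_n(v)\big)_+^2\,dv,
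\end{equation}
where $z_n(v)=\frac{n-1}{n+1}v^{-2/(n+1)}$ has mean value $1$. Equality in \eqref{square} forces equality in \eqref{mainIneq} for some value of $K$. It therefore suffices to show that
\begin{equation}\label{PhiBound}
	\Phi_n(t)\le(1+2t/m)_+^m\qquad\text{for all }t\in\R .
\end{equation}

Let $n=5$. For $t\ge0$ we have $\Phi_5=1+2t+\frac43t^2$, and for $t\le0$ we have $\Phi_5=(1+\frac23t)_+^3$. Both expressions satisfy \eqref{PhiBound} with $m=3$.

Let $n>5$. The function $z_5-z_n$ has mean value zero and changes sign once, from positive to negative, at some $v_0$. Since $z_n$ is decreasing, every convex $C^1$ function $\psi$ satisfies
\[
	\psi(z_5)-\psi(z_n)\ge\psi'(z_n)(z_5-z_n)\ge\psi'(z_n(v_0))(z_5-z_n).
\]
Integrating with $\psi(z)=(1+tz)_+^2$ gives $\Phi_n\le\Phi_5$.

Let $n=4$. For $t\ge0$ we have $\Phi_4=1+2t+\frac95t^2\le(1+t/5)^{10}$, and $\Phi_4=0$ for $t\le-\frac53$. For $t=-\frac53x^2$ with $0\le x<1$, we compute $\Phi_4=(1-x)^3(1+3x+\frac83x^2)$. Hence
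\[
	-\frac{d}{dx}\log\Phi_4=\frac{20x}{3}\cdot\frac{1+2x}{1+2x-\frac13x^2-\frac83x^3}\ge\frac{20x}{3}\cdot\frac1{1-\frac13x^2}.
\]
Integrating from $x=0$ gives $\Phi_4\le(1-x^2/3)^{10}=(1+t/5)^{10}$.
\qed

\section{Generalizations}\label{Sec_gen}

In this section we apply the same method to other model spaces. For flat tori no cone is needed.

\medskip

\noindent\emph{Proof of Theorem~\ref{torusThm}.}
Take $k=n$ in Lemma~\ref{weightLemma}, so that $p=2n/(n+1)$. For $0<\epsilon<1$, small and large constants are sub- and supersolutions of
\[
	-2\Delta w+(R_g-K)w+Kw^{1+q}=\epsilon\qquad\text{on }M .
\]
So there is a positive solution $w=w_\epsilon$, bounded above independently of $\epsilon$. As in Lemma~\ref{pdeLemma},
\[
	\int_Mw^{1+q}\le\int_M(1-R_g/K)_+^p+C\epsilon .
\]

Let $X\to M$ be the pull-back of the covering $\R^n\to\T^n$, and let $\tilde f:X\to\R^n$ be the lift of $f$. It is proper and has the same degree as $f$. For $\ell>0$, the data
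\[
	\rho=w,\qquad\kappa=\frac{\ell K}{2p}\,w,\qquad F=\tilde f/\ell
\]
form an $n$-configuration with $h_y=\frac{K}{2p}w(\ell y-\tilde f)$. Lemma~\ref{weightLemma} gives $G_1\le\ell^{-n}\Xi(w)$. Moreover, $\Bcal_y\le C_\epsilon-|\ell y-\tilde f|^2/C_\epsilon$, so $G_1$ vanishes where $|\tilde f|\ge\ell+C_\epsilon$. We apply Theorem~\ref{sliceThm} and let $\ell\to\infty$. Counting fundamental domains, we obtain
\[
	|\deg f|\,\vol(\T^n)\le\int_M\Xi(w)\le\int_Mw^{1+q}\le\int_M(1-R_g/K)_+^p+C\epsilon .
\]
Letting $\epsilon\to0$ proves the inequality. In the case of equality, we argue as in the proof of Theorem~\ref{mainThm}. The functions $w_\epsilon$ subconverge to $1$, so $R_g\equiv0$. Then $\vol(M)=|\deg f|\,\vol(\T^n)$, and $f$ is a Riemannian covering.
\qed

\medskip

Next we return to the setting of \cite{HLS}, now in all dimensions and with no lower bound on the scalar curvature.

\begin{cor}\label{capCor}
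Let $(\Omega,\hat g)$ be a closed geodesic ball of radius $T\in(0,\pi)$ in $\S^n$, where $n\ge3$. Let $g\ge\hat g$ be a metric on $\Omega$ with $H_g\ge H_{\hat g}$ on $\partial\Omega$. Suppose either that $T=\pi/2$, or that $g$ and $\hat g$ induce the same metric on $\partial\Omega$. Then, for every $K>0$,
\[
	\int_\Omega\Psi\Big(\frac{n(n-1)-R_g}{K}\Big)\,d\vol_g\ge\vol_{\hat g}(\Omega).
\]
\end{cor}

\begin{proof}
In the first case, let $M$ be the double of $(\Omega,g)$. In the second case, let $M$ be the union of $(\Omega,g)$ and the complementary round cap. In both cases $M$ has a $1$-Lipschitz map of degree one to $\S^n$, and the jump in mean curvature along $\partial\Omega$ has the favorable sign.

By \cite[Proposition 3.1]{Miao}, the metric of $M$ is a uniform limit of smooth metrics $g_i$ whose scalar curvatures are uniformly bounded below and converge locally uniformly away from $\partial\Omega$. We smooth the map and scale $g_i$ by factors tending to $1$, so that Theorem~\ref{mainThm} applies. The integrands are uniformly bounded, and \eqref{mainIneq} passes to the limit. In the first case the two halves contribute equally. In the second case the round cap contributes exactly its volume, because $\Psi(0)=1$.
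\end{proof}

\begin{remark}\label{openRmk}
If $f$ is area-nonincreasing and its largest singular value $\lambda_1$ lies in $[1,n-1]$, then $|df|_1\le\lambda_1+(n-1)/\lambda_1\le n$. So our results apply to all area-nonincreasing maps with Lipschitz constant at most $n-1$. The method says nothing about general area-nonincreasing maps.
\end{remark}

\begin{remark}
The constants in our inequalities are sharp, since the model spaces give equality. We do not know the smallest possible exponents, nor whether Theorem~\ref{powerThm} holds for some $m$ when $n=3$.
\end{remark}

\end{document}
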